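\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{PropA}{Proposition}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\Ha}{\mathcal H^{n-1}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title{Lipschitz continuity of the isoperimetric profile of clusters, uniformly in the number of chambers, and existence of regular optimal foams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

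\noindent{\sc abstract}. We prove that the least perimeter of a cluster of $N$ prescribed volumes, in $\R^n$ or in a cubic flat torus, is Lipschitz in the volumes with a constant that depends only on $n$ and on the smallest volume. Hence, in a minimizing cluster of $N$ unit volumes, the pressures, the number of components of a chamber and the diameters of these components are bounded independently of $N$. We then consider Kelvin's problem with volumes at most one, which has the same infimum as the problem with unit volumes. We show that in every dimension it is solved by a locally minimizing foam with connected cells of uniformly bounded diameter and with bounded pressures. In $\R^3$ this foam obeys Plateau's laws.

\bigskip
\centerline{{\bf AMS subject classification:} 49Q20, 49Q05, 53A10, 52C22.}
\tableofcontents

\section{Introduction}\label{S:intro}

The dimension $n\ge2$ is fixed, and $c,C$ stand for positive constants depending on $n$ alone. The ambient space $X$ is $\R^n$ or a cubic torus $\T_L=\R^n/L\Z^n$. We write $|E|$ for the volume of a set, $P(E;U)$ for its perimeter in $U$, $\partial^*E$ for its reduced boundary and $E^{(1)}$ for its points of density one. Two sets \emph{meet} if they intersect in positive measure, and $\spt E$ consists of the points all of whose neighbourhoods meet $E$.

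A \emph{partition} $\E=(E_j)$ is a countable family of disjoint measurable sets, the \emph{chambers}, which cover $X$ up to a null set and whose perimeters have locally finite sum. Empty chambers are allowed. The \emph{interface} of $\E$ is $\Sigma=\bigcup_{i\ne j}\partial^*E_i\cap\partial^*E_j$, and
\[
P(\E;U):=\tfrac12\sum_jP(E_j;U)=\Ha(\Sigma\cap U),\qquad P(\E):=P(\E;X).
\]
Up to an $\Ha$-null set, $\Sigma$ is the complement of $\bigcup_jE_j^{(1)}$ \cite[Theorem 4.17]{AFP}. All our cut-and-paste estimates follow from this fact. We denote by $\E\triangle\F$ the set of points with different labels in $\E$ and $\F$, and by $\Gamma$ the set of points lying in the supports of at least two chambers of $\E$. When $\Gamma$ is closed, the connected components of $X\setminus\Gamma$ are called the \emph{cells} of $\E$.

\subsection{The isoperimetric profile and Kelvin's problem}

\begin{Def}
An \textbf{$N$-cluster} in $\R^n$ is a partition $(E_0,\dots,E_N)$ in which only the exterior $E_0$ has infinite volume. An $N$-cluster in $\T_L$ is a partition $(E_1,\dots,E_N)$. The \textbf{isoperimetric profile} is
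\[
I(v):=\inf\{P(\E):\ \E\text{ is an $N$-cluster with }|E_j|=v_j\text{ for }1\le j\le N\}.
\]
It is defined on \textbf{volume vectors} $v\in[0,\infty)^N$, subject to $\sum v_j=L^n$ in the torus. A cluster attaining the infimum is called \textbf{minimizing}.
\end{Def}

Minimizing clusters exist for every $v$, and in $\R^n$ their chambers $E_1,\dots,E_N$ are bounded \cite{Alm}, \cite[Theorem 29.1]{Mag}. Kelvin's problem is the counterpart with infinitely many chambers.

\begin{Def}
The \textbf{density} of a partition $\E$ of $\R^n$ is
\[
\liminf_{R\to\infty}P(\E;B_R)/|B_R|.
\]
We let $\kappa_n$ be its infimum over the partitions into chambers of volume one (\textbf{strong formulation}). We let $\tilde\kappa_n$ be its infimum over the partitions into chambers of volume at most one (\textbf{weak formulation}).
\end{Def}

\subsection{Main results}

We begin with an elementary observation, for which no novelty is claimed.

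\begin{PropA}\label{P:equiv}
$\kappa_n=\tilde\kappa_n$.
\end{PropA}

The main result is the following.

\begin{Thm}[Lipschitz continuity, uniformly in $N$]\label{T:lip}
There is $\Lambda=\Lambda(n)$ such that, for every $N$ and all volume vectors $v,w$ of length $N$ with $m:=\min_jv_j>0$,
\begin{equation}\label{E:lip}
I(v)\le I(w)+\Lambda\,m^{-1/n}\sum_{j=1}^N|v_j-w_j|.
\end{equation}
\end{Thm}

A single ball in $\R^n$ shows that the power of $m$ is the right one.

\begin{Cor}[Uniform regularity of minimizing clusters]\label{C:reg}
Let $\E$ be a minimizing $N$-cluster in $X$ with $\min_jv_j=1$. Then $\Gamma$ is closed, and the following hold with constants independent of $N$, $v$ and $L$.
\begin{enumerate}
\item[(a)] There are pressures $p_j\in[-\Lambda,\Lambda]$ such that, for every smooth compactly supported vector field $Y$,
\begin{equation}\label{E:pressure}
\int_\Sigma\dv_\Sigma Y\,d\Ha=\sum_{j\ge1}p_j\int_{E_j}\dv Y.
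\end{equation}
\item[(b)] Every unit ball meets at most $C$ cells. For $x\in\Gamma$ and $r\le1$ one has $cr^{n-1}\le\Ha(\Gamma\cap B_r(x))\le Cr^{n-1}$.
\item[(c)] Every cell $D$ satisfies $|D|\ge c$ and $\diam D\le C|D|$. For $j\ge1$, the chamber $E_j$ consists of at most $Cv_j$ cells, and $P(E_j)\le Cv_j$.
\end{enumerate}
\end{Cor}

\begin{Thm}[A regular solution of Kelvin's problem]\label{T:foam}
There is a partition $\E=(E_j)_{j\ge1}$ of $\R^n$ into connected open sets with the following properties.
\begin{enumerate}
\item[(a)] $c\le|E_j|\le1$ and $\diam E_j\le C$ for all $j$. Every unit ball meets at most $C$ chambers.
\item[(b)] For every ball $B$ and every partition $\F$ with $\E\triangle\F\Subset B$,
\begin{equation}\label{E:foam}
P(\E;B)\le P(\F;B)+\Lambda\sum_j(|F_j|-1)^+.
\end{equation}
In particular, no compactly supported change that keeps all volumes at most one lowers the area. Moreover \eqref{E:pressure} holds with $|p_j|\le\Lambda$.
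\item[(c)] $|P(\E;Q)-\kappa_nR^n|\le2nR^{n-1}$ for every cube $Q$ of side $R$. In particular $\E$ has density $\kappa_n$.
\end{enumerate}
\end{Thm}

\begin{Rem}
Near each point this foam has finitely many chambers, and the last term of \eqref{E:foam} is at most $\Lambda|\E\triangle\F|$. So the local regularity theory of clusters applies. Outside a closed $\Ha$-null set, $\Gamma$ is an analytic hypersurface of locally constant mean curvature \cite{Alm}, \cite[Chapter 30]{Mag}. For $n=3$ its only singularities are those allowed by Plateau's laws \cite{Tay}; see also \cite{LM}.
\end{Rem}

\begin{Rem}
For $n=2$, the interface of a minimizing cluster consists of arcs of constant curvature meeting in threes at $120^\circ$ \cite{Mor94}. Corollary \ref{C:reg} and the Gauss--Bonnet formula therefore give a universal bound on the number of sides of a component of a bubble in a minimizing cluster of equal areas.
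\end{Rem}

\begin{Rem}
We do not prove that the chambers of a minimizing cluster are connected, nor that all chambers in Theorem \ref{T:foam} have volume exactly one. The proof of Proposition \ref{P:equiv} turns that foam into a solution of the strong formulation, with the same interface outside a tube of unit cross-section. We say nothing about the value of $\kappa_n$.
\end{Rem}

Almgren's theory \cite{Alm} rests on volume-fixing variations, which correct small errors in the volumes at a cost proportional to the error. The correction is passed from chamber to chamber, and its constants depend on the cluster; see \cite[Chapter 29]{Mag}, and \cite{EF} for the related penalization of a single volume constraint. This gives no information as $N\to\infty$, which is the regime of foams.

Connectedness of the chambers is a long-standing question \cite{SM}. After the component bounds of Hutchings \cite{Hut}, it was established for $N\le n$ in $\R^n$ by Milman and Neeman \cite{MN}. For large $N$ in the plane, Hales' theorem \cite{Hal} and its refinements \cite{HM,CM,CDM} control the total perimeter and, under suitable hypotheses, the shape of most chambers. To our knowledge, no bound independent of $N$ was known for the pressures, for the number of components of a chamber or for their diameters, even for equal areas in the plane.

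As for Kelvin's problem, Morgan \cite{Mor08} proved that the infimum is attained, and periodic minimizers with a fixed number of chambers per period are studied in \cite{Cho,CN}. A partition of least density can be altered at will on a bounded set, so attaining the infimum implies no regularity. For $n\ge3$ we know of no earlier proof that an optimal foam exists with uniformly bounded cells and bounded pressures.

Our method starts from the idea by which Mu\~noz Flores and Nardulli \cite{MFN}, following Gallot \cite{Gal}, proved H\"older continuity of the isoperimetric profile in bounded geometry. A volume $t$ is added by means of a ball placed far away, or removed at a place found by averaging, and in both cases the cost is $Ct^{1-1/n}$ with constants coming from the ambient geometry. For clusters this surgery has the merit of leaving all other chambers untouched, so its cost does not depend on $N$. We use it for \emph{large} $t$, where it is cheaper than any linear cost. Suppose a chamber had a high pressure. We would deflate it by a volume $t$, spreading the deformation over many interior balls so that the second-order terms are negligible. This gains an area proportional to $t$, and the surgery gives the volume back for only $Ct^{1-1/n}$. In this way the H\"older estimate improves itself to a Lipschitz one.

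\subsection{Plan of the article}
\begin{enumerate}
\item Section \ref{S:move} contains the surgery lemma and the proof of Proposition \ref{P:equiv}.
\item Section \ref{S:local} gives local estimates for almost minimal partitions with any number of chambers.
\item Section \ref{S:lip} proves Theorem \ref{T:lip} and Corollary \ref{C:reg}.
\item Section \ref{S:foam} proves Theorem \ref{T:foam}.
\end{enumerate}

\section{Moving a volume, and equivalence of the two formulations}\label{S:move}

The next lemma adapts the surgery of \cite{MFN}. We count only the newly created interface, so no bound on the perimeter of the chamber is needed.

\begin{Lem}\label{L:move}
Let $\E$ be a partition of $X$ with $P(\E)<\infty$, let $E_i$ be a bounded chamber, and let $0<t\le|E_i|$. A subset of $E_i$ of volume $t$ can be transferred to any other chamber, possibly an empty one, so that the perimeter increases by at most $C_0t^{1-1/n}$, where $C_0=8n+1$. The same holds for $i=0$ if $\E$ is a cluster in $\R^n$ with $E_1,\dots,E_N$ bounded.
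\end{Lem}

\begin{proof}
For $i=0$, transfer a distant ball of volume $t$. Otherwise choose $\rho\in[t^{1/n}/2,t^{1/n}]$, with $L/\rho$ an integer if $X=\T_L$. By Fubini's theorem, some translate of the grid of mesh $\rho$ intersects $E_i^{(1)}$ in area at most $n|E_i|/\rho$. For the finitely many cubes $Q$ of this grid that meet $E_i$, put
\[
u_Q=|E_i\cap Q|,\qquad a_Q=\Ha(E_i^{(1)}\cap\partial Q).
\]
Then $\sum a_Q\le(2n/\rho)\sum u_Q$. List the cubes by increasing ratio $a_Q/u_Q$. The same inequality then holds for every initial segment of the list.

Take the shortest initial segment with $\sum u_Q\ge t$. Since $u_Q\le\rho^n\le t$, it has $\sum u_Q\le2t$, and therefore $\sum a_Q\le8nt^{1-1/n}$. Trim its last cube by a hyperplane parallel to a face, so that the resulting union $D$ satisfies $|E_i\cap D|=t$. Transferring $E_i\cap D$ creates new interface only in $E_i^{(1)}\cap\partial D$, which has area at most $\sum a_Q+\rho^{n-1}\le C_0t^{1-1/n}$.
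\end{proof}

In $\R^n$, applying the lemma to one chamber after another gives
\begin{equation}\label{E:holder}
|I(v)-I(w)|\le C_0\sum_j|v_j-w_j|^{1-1/n}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:equiv}]
Clearly $\tilde\kappa_n\le\kappa_n$. Let $(F_j)_{j\ge1}$ be a partition with $|F_j|\le1$. Put $H=[0,\infty)\times[0,1]^{n-1}$ and $\delta_j=1-|F_j\setminus H|$. Slice the tube $H$ into consecutive boxes of lengths $\delta_1,1,\delta_2,1,\dots$. Join the box of length $\delta_j$ to $F_j\setminus H$, and make each interposed unit cube a new chamber. All chambers now have volume one. The added interface has area $O(R)$ in $B_R$, so the density has not increased.
\end{proof}

\section{Almost minimal partitions}\label{S:local}

The arguments of this section are essentially those of Massari, Tamanini and Congedo \cite{MT,TC}. We include them because we need constants that do not depend on the number of chambers.

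\begin{Def}
A partition $\E$ of $\R^n$ is \textbf{$(\lambda,\rho)$-minimal} if
\[
P(\E;B)\le P(\F;B)+\lambda|\E\triangle\F|
\]
whenever $B$ is a ball of radius less than $\rho$ and $\E\triangle\F\Subset B$. It is \textbf{almost minimal} if it is $(2,2)$-minimal. A partition of $\T_L$, with $L>8$, is almost minimal if its periodic lift is.
\end{Def}

Merging chambers does not increase the perimeter, so it suffices to test competitors that use the labels of $\E$. Filling a ball with a single label shows that an almost minimal partition satisfies
\begin{equation}\label{E:upper}
P(\E;B_r(x))\le Cr^{n-1}\qquad(r\le1).
\end{equation}

\begin{Lem}\label{L:elim}
For each $k\ge1$ there is $\eta_k=\eta_k(n)>0$ with the following property. Let $\E$ be almost minimal, let $r\le1$, and let $W$ be the complement of the union of at most $k$ chambers. If $|W\cap B_r(x)|\le\eta_kr^n$, then $|W\cap B_{r/2}(x)|=0$.
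\end{Lem}

\begin{proof}
Write $B_s=B_s(x)$ and $u(s)=|W\cap B_s|$. Let $E_j$ be one of the given chambers. Transferring $W\cap B_s$ to $E_j$ shows that, for almost every $s<r$,
\[
\Ha(B_s\cap\partial^*W\cap\partial^*E_j)\le u'(s)+2u(s).
\]
Summing over $j$ and using the isoperimetric inequality, we get
\[
cu^{1-1/n}\le P(W\cap B_s)\le(k+1)u'+2ku.
\]
If $\eta_k$ is small, the last term is absorbed on the left. Then $(u^{1/n})'\ge c/(k+1)$ almost everywhere on $\{u>0\}$. If $u(r/2)>0$, this gives $u(r)\ge(cr/(2k+2))^n$, which is false for small $\eta_k$.
\end{proof}

\begin{Lem}\label{L:cpt}
Let $\E^h$ be $(\lambda_h,\rho_h)$-minimal, with $2\ge\lambda_h\to\lambda$ and $2\le\rho_h\to\rho\le\infty$. After relabelling and passing to a subsequence, there is a $(\lambda,\rho)$-minimal partition $\E$ such that $|(\E^h\triangle\E)\cap B_R|\to0$ for every $R$, and the measures $P(\E^h;\cdot)$ converge weakly to $P(\E;\cdot)$. If $r\le1$ and $B_r(x)$ meets only $k$ chambers of $\E$, then $B_{r/2}(x)$ meets at most $k$ chambers of $\E^h$ for large $h$.
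\end{Lem}

\begin{proof}
Label the chambers so that $\int_{E_j^h}e^{-|x|}dx$ is nonincreasing in $j\ge1$. Then $|E_j^h\cap B_R|\le C_R/j$. The relative isoperimetric inequality and \eqref{E:upper} give
\[
\sum_{j>k}|E_j^h\cap B_R|\le C_Rk^{-1/n}
\]
for large $k$, uniformly in $h$. Compactness in $BV$ now yields a limit partition $\E$.

Let $\E\triangle\F\Subset B_s(x)$, and let $\F^h$ be equal to $\F$ in $B_s(x)$ and to $\E^h$ outside. By the coarea formula, for almost every such $s$ and along a further subsequence,
\begin{equation}\label{E:glue}
P(\F^h;\overline{B_s(x)})\le P(\F;B_s(x))+o(1).
\end{equation}
For $s<\rho$ it follows that
\[
\limsup_hP(\E^h;B_s(x))\le P(\F;B_s(x))+\lambda|\E\triangle\F|.
\]
Together with lower semicontinuity, this proves that $\E$ is $(\lambda,\rho)$-minimal. Taking $\F=\E$, it also proves that the measures converge. The last assertion follows from Lemma \ref{L:elim}.
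\end{proof}

\begin{Prop}\label{P:local}
There is $r_0=r_0(n)>0$ such that every almost minimal partition $\E$ of $X$ has the following properties.
\begin{enumerate}
\item[(i)] Every unit ball meets at most $C$ chambers. For $x\in\spt E_j$ and $r\le1$ one has $|E_j\cap B_r(x)|\ge cr^n$.
\item[(ii)] $\Gamma$ is closed and $\Ha(\Gamma\setminus\Sigma)=0$. For $x\in\Gamma$ and $r\le1$ one has $P(\E;B_r(x))\ge cr^{n-1}$.
\item[(iii)] Each $E_j$ contains, up to null sets, at least $c|E_j|$ disjoint balls of radius $r_0$.
\item[(iv)] The cells form an almost minimal partition with the same interface. Every cell $D$ satisfies $|D|\ge c$ and $\diam D\le C|D|$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) We may work in $\R^n$. Call a point \emph{bad} if each of its neighbourhoods meets infinitely many chambers. By the last assertion of Lemma \ref{L:cpt}, if $0$ is bad for all terms of a sequence, it is bad for the limit. We exclude bad points by Federer's dimension reduction.

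A blow-up at a bad point is a $(0,\infty)$-minimal partition for which $0$ is bad. The interface of any $(0,\infty)$-minimal partition is a stationary varifold. By the monotonicity formula \cite[\S17]{Sim} and the convergence of the measures, any blow-up of such a partition satisfies $x\cdot\nu=0$ almost everywhere on its interface, where $\nu$ is the normal. The chambers of the blow-up are therefore cones.

Thus, if bad points exist, there are $(0,\infty)$-minimal partitions into cones for which $0$ is bad. Choose one whose chambers are all invariant under a linear subspace $Z$ of the largest possible dimension. Clearly $Z\ne\R^n$. The support of each of the infinitely many non-null chambers contains a point of the unit sphere of $Z^\perp$, so this sphere contains a bad point $y$. A blow-up at $y$ is a partition into cones for which $0$ is bad, and it is invariant under $Z+\R y$. This is a contradiction.

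Suppose now that the number of chambers meeting $B_1$ tends to infinity along a sequence of almost minimal partitions. A limit of the sequence has no bad points. Covering $\overline{B_1}$ by finitely many small balls, we contradict the last assertion of Lemma \ref{L:cpt}. This proves the first claim. For the second, apply Lemma \ref{L:elim} to the chambers other than $E_j$ that meet $B_r(x)$.

(ii) By (i), the supports form a locally finite closed cover, so $\Gamma$ is closed. The lower bound follows from (i) and the relative isoperimetric inequality. It implies $\Ha(\Gamma\setminus\Sigma)=0$, because the measure $P(\E;\cdot)$ has zero $(n-1)$-density at $\Ha$-almost every point outside $\Sigma$.

(iii) Let $x\in\spt E_j$ and $r\le1/8$. By (ii), \eqref{E:upper} and Vitali's covering lemma, the points of $B_{1/2}(x)$ within distance $r$ of $\Gamma$ have volume at most $Cr$. Since $|E_j\cap B_{1/2}(x)|\ge c$, some point of $\spt E_j\cap B_{1/2}(x)$ is at distance at least $r_0$ from $\Gamma$, for a suitable $r_0\le1/8$. The ball of radius $r_0$ about that point is connected and misses $\Gamma$, so it lies in $E_j$ up to a null set. Now let $x$ run over a maximal $2$-separated subset of $\spt E_j$. Such a subset has at least $c|E_j|$ points.

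(iv) Each cell has its boundary in $\Gamma$, and so has locally finite perimeter \cite[Proposition 3.62]{AFP}. A point lies in the reduced boundary of at most two cells. Hence the cells form a partition with interface contained in $\Gamma$. Since $\E$ is obtained from it by merging, the two interfaces agree up to an $\Ha$-null set. Performing the same merging in any competitor shows that the partition into cells is almost minimal.

By (i), $|D\cap B_1(x)|\ge c$ for every $x$ in a cell $D$. Being connected, $D$ contains at least $\frac14\diam D$ points at mutual distances at least $2$. Hence $\diam D\le C|D|$.
\end{proof}

\section{Lipschitz continuity of $I$, uniformly in $N$}\label{S:lip}

The following lemma says that the volumes of large chambers can be changed by a fixed amount, however big, at a cost that is almost exactly linear. The deformation is a linearized form of the prescribed Jacobian construction of Dacorogna and Moser \cite{DM}.

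\begin{Lem}\label{L:deform}
For every $t\ge1$ there is $V_t=V_t(n)$ with the following property. Let $\E$ be an almost minimal partition of $X$ with $P(\E)<\infty$. Let $\tau_j$ be real numbers, finitely many of them nonzero, such that $\sum|\tau_j|\le2t$ and $\tau_j=0$ unless $V_t\le|E_j|<\infty$. If $X$ is a torus, assume also that $\sum\tau_j=0$. Then there are $a\in\R$ and diffeomorphic images $\E^s$ of $\E$, for $|s|\le1$, such that
\begin{equation}\label{E:deform}
P(\E^s)\le P(\E)+as+s^2,\qquad
\sum_{|E_j|<\infty}\bigl||E_j^s|-|E_j|-s\tau_j\bigr|\le s^2.
\end{equation}
\end{Lem}

\begin{proof}
Let $M$ be a large integer. If $V_t\ge CM$, Proposition \ref{P:local}(iii) gives $M$ disjoint balls $B_{r_0}(x_{j,1}),\dots,B_{r_0}(x_{j,M})$ in each chamber with $\tau_j\ne0$. Fix $\varphi\in C_c^\infty(B_{r_0})$ with $\int\varphi=1$, and put
\[
f=\sum_j\frac{\tau_j}M\sum_{l=1}^M\varphi(\cdot-x_{j,l}).
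\]
Then $\int_{E_j}f=\tau_j$ for all $j$. The supports are disjoint, so in the Sobolev space $H^n=W^{n,2}$ we have $\|f\|_{H^n}^2\le Ct^2/M$.

Let $Y=\nabla\Delta^{-1}f$. Here $\Delta^{-1}f$ is the Newtonian potential in $\R^n$, and in the torus it exists because $\int f=0$. The field $Y$ is smooth and $\dv Y=f$. The Fourier multiplier $\xi\otimes\xi/|\xi|^2$ has Hilbert--Schmidt norm one, so $\|DY\|_{H^n}=\|f\|_{H^n}$. The Sobolev inequality gives
\[
\sup_{B_1(x)}|DY|^2\le C\|DY\|^2_{H^n(B_2(x))}.
\]
Multiplying by $P(\E;B_1(x))\le C$ and integrating in $x$ bounds $\int_\Sigma|DY|^2$. Altogether,
\begin{equation}\label{E:small}
\|DY\|_\infty^2+\int_X|DY|^2+\int_\Sigma|DY|^2\,d\Ha\le Ct^2/M.
\end{equation}

For large $M$ we have $\|DY\|_\infty\le1/2$, so $\Phi_s=\mathrm{id}+sY$ is a diffeomorphism for $|s|\le1$. Its Jacobian and its tangential Jacobian along $\Sigma$ satisfy
\[
|\det D\Phi_s-1-sf|\le Cs^2|DY|^2,\qquad
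J_\Sigma\Phi_s\le1+s\dv_\Sigma Y+Cs^2|DY|^2.
\]
Put $\E^s=\Phi_s(\E)$ and $a=\int_\Sigma\dv_\Sigma Y\,d\Ha$. The area formula and \eqref{E:small} give \eqref{E:deform} once $M\ge Ct^2$.
\end{proof}

We now fix the constants, which depend only on $n$. Since the exponent in Lemma \ref{L:move} is less than one, we can choose $t\ge1$ with
\begin{equation}\label{E:t}
t>2+C_0t^{1-1/n}.
\end{equation}
We then set $V=V_t+t+9^n$ and $\Lambda=V^{1/n}$.

In the torus there is no exterior to absorb volume, and we need one more lemma. Given finitely or countably many numbers $v_j\ge V$, consider the functional
\begin{equation}\label{E:Jtorus}
\J(\E)=P(\E)+\sum_j(|E_j|-v_j)^+
\end{equation}
on the partitions of $\T_L$ with these labels, where $L>8$. Its minimizers are almost minimal.

\begin{Lem}\label{L:collect}
Let $\E$ minimize \eqref{E:Jtorus}, and put $d_j=|E_j|-v_j$. If $d_k\le-t$ for some $k$, then $\sum_jd_j^+<t$.
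\end{Lem}

\begin{proof}
Suppose that $T=\sum d_j^+\ge t$, and fix $i$ with $d_i>0$. We collect an excess $t$ in the chamber $i$, by applying Lemma \ref{L:deform} with
\[
\tau_j=t\,(\delta_{ij}-d_j^+/T).
\]
These numbers have zero sum. They vanish outside the finitely many chambers with $d_j>0$, and these chambers have volume greater than $V$. For small $|s|$, \eqref{E:deform} therefore gives $\J(\E^s)\le\J(\E)+as+2s^2$. By minimality $a=0$.

Since $\tau_i\ge0$, we have $|E_i^1|\ge V-1\ge t$. By Lemma \ref{L:move}, transfer a volume $t$ from chamber $i$ to chamber $k$ in $\E^1$, and call the result $\F$. Then
\[
P(\F)\le P(\E)+1+C_0t^{1-1/n}.
\]
Up to errors whose absolute values have sum at most $1$, the numbers $|F_j|-v_j$ are $d_j-td_j^+/T+t\delta_{jk}$. The positive parts of the latter have sum $T-t$. Hence
\[
\J(\F)\le\J(\E)-t+2+C_0t^{1-1/n}<\J(\E),
\]
which is impossible.
\end{proof}

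\begin{proof}[Proof of Theorem \ref{T:lip}]
By scaling we may assume that $m=V$, so that the coefficient in \eqref{E:lip} equals $1$. In the torus this forces $L>8$.

\emph{The case $X=\R^n$.} For $N$-clusters put
\[
\J(\E)=P(\E)+\sum_{j=1}^N\bigl||E_j|-v_j\bigr|.
\]
By \eqref{E:holder}, the function $w\mapsto I(w)+\sum|w_j-v_j|$ attains its minimum on $[0,\infty)^N$. A minimizing cluster $\E$ for a minimum point minimizes $\J$. It is almost minimal, and its chambers $E_1,\dots,E_N$ are bounded. It suffices to prove that $d_j=|E_j|-v_j$ vanishes for every $j$, since then $I(v)=\min\J$, which is \eqref{E:lip}.

First, $|d_j|<t$ for all $j$. Otherwise, moving a volume $t$ between $E_j$ and the exterior in the appropriate direction would lower $\J$ by at least $t-C_0t^{1-1/n}>0$. In particular $|E_j|\ge V_t$.

Suppose that $d_i\ne0$. Apply Lemma \ref{L:deform} with $\tau_i=t\operatorname{sign}d_i$ and $\tau_j=0$ for $j\ne i$. For small $|s|$ we have $|d_i+s\tau_i|=|d_i|+st$, and so
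\[
\J(\E)\le\J(\E^s)\le\J(\E)+(a+t)s+2s^2.
\]
This forces $a=-t$. Taking $s=1$ in \eqref{E:deform}, we obtain
\[
P(\E^1)\le P(\E)-t+1.
\]
We now undo the change of volume by Lemma \ref{L:move}. If $\tau_i<0$, we transfer a volume $t$ from the exterior to $E_i^1$. If $\tau_i>0$, we transfer it from $E_i^1$ to the exterior, which is possible because $|E_i^1|\ge t$. The volumes of the resulting cluster $\F$ differ from those of $\E$ by at most $1$ in total. Therefore
\begin{equation}\label{E:contra}
\J(\F)\le\J(\E)-t+2+C_0t^{1-1/n}<\J(\E),
\end{equation}
a contradiction.

\emph{The case $X=\T_L$.} By compactness in $BV$, the functional \eqref{E:Jtorus} has a minimizer $\E$ among $N$-clusters. Again it suffices to prove that all $d_j$ vanish. Now $\sum d_j=0$, so $d_k\le-t$ would imply $\sum d_j^+\ge t$, contrary to Lemma \ref{L:collect}. Hence every chamber has volume at least $V_t$.

If some $d_j$ is nonzero, choose $i,k$ with $d_i>0>d_k$. Apply Lemma \ref{L:deform} with $\tau_i=t$, $\tau_k=-t$, and $\tau_j=0$ otherwise. As before, minimality for small $|s|$ gives $a=-t$. Transferring a volume $t$ from chamber $i$ to chamber $k$ in $\E^1$ leads again to \eqref{E:contra}.
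\end{proof}

\begin{proof}[Proof of Corollary \ref{C:reg}]
Compare $\E$ with $(\mathrm{id}+sY)(\E)$ by means of \eqref{E:lip}, and let $s\to0$ from both sides. We get
\begin{equation}\label{E:HB}
\Bigl|\int_\Sigma\dv_\Sigma Y\,d\Ha\Bigr|\le\Lambda\sum_{j\ge1}\Bigl|\int_{E_j}\dv Y\Bigr|.
\end{equation}
So the first variation of area is a linear function of the vector $(\int_{E_j}\dv Y)_j\in\ell^1$, with norm at most $\Lambda$. The Hahn--Banach theorem gives (a).

By \eqref{E:lip}, the dilation of $\E$ by the factor $\Lambda$ is almost minimal. Assertions (b) and (c) then follow from \eqref{E:upper} and Proposition \ref{P:local}. For the bound on $P(E_j)$, note that by part (i) of that proposition the support of the dilated chamber is covered by at most $Cv_j$ unit balls.
\end{proof}

\section{Existence of a regular optimal foam}\label{S:foam}

\begin{proof}[Proof of Theorem \ref{T:foam}]
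In the first three steps the volume bound is $V$ instead of $1$, and the coefficient in \eqref{E:foam} is $1$. A final dilation by $1/\Lambda$ gives the normalization of the statement.

\emph{Step 1: periodic minimizers.} For large $L$, minimize \eqref{E:Jtorus} over the partitions of $\T_L$ with countably many labels and with all $v_j=V$. A minimizer exists by the compactness theorem for partitions \cite[Theorem 4.19]{AFP}. Passing to its cells preserves the perimeter and does not increase the penalty, so we may assume that its chambers are cells.

By Proposition \ref{P:local} only finitely many chambers are nonempty. Some label thus has $d_k=-V\le-t$, and Lemma \ref{L:collect} shows that the total excess $\sum(|E_j|-V)^+$ is less than $t$. Every cell then has volume at most $V+t$, and hence diameter at most a constant $D=D(n)$. For large $L$ the cells lift homeomorphically to $\R^n$. Giving distinct labels to distinct lifts, we obtain an almost minimal partition $\E^L$ of $\R^n$, by Proposition \ref{P:local}(iv).

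\emph{Step 2: the limit.} Consider the total excess of the cells meeting $B_{\sqrt L}(x)$. Its average over $x\in\T_L$ is at most $Ct(\sqrt L+D)^n/L^n$. After translating $\E^L$, we may therefore assume that the total excess of the cells meeting $B_{\sqrt L}(0)$ tends to zero.

By Lemma \ref{L:cpt}, a subsequence of the $\E^L$ converges to an almost minimal partition $\E^\infty$. Its chambers have volume at most $V$ and, up to null sets, diameter at most $D$. Let $\E$ be the partition into the cells of $\E^\infty$. Proposition \ref{P:local} gives (a).

\emph{Step 3: minimality.} Let $\E\triangle\F\Subset B$. Let $W$ be the union of the chambers of $\E^\infty$ that meet $B$; it is bounded. Define $\G$ to be $\E^\infty$ outside $W$ and $\F$ inside $W$, using in $W$ new labels that occur in no $\E^L$. If $W\Subset B_s$, then
\begin{equation}\label{E:relabel}
\begin{split}
P(\G;B_s)-P(\E^\infty;B_s)&\le P(\F;B)-P(\E;B),\\
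\sum_j(|G_j|-V)^+&\le\sum_j(|F_j|-V)^+.
\end{split}
\end{equation}

Let $\G^L$ be equal to $\G$ in $B_s$ and to $\E^L$ outside, with $s$ chosen so that \eqref{E:glue} holds. For large $L$, the chambers of $\G^L$ that differ from those of $\E^L$ lie in $B_{s+D}$. Their total excess is therefore at most
\[
\sum_j(|G_j|-V)^++|(\G^L\triangle\G)\cap B_{s+D}|,
\]
and the last term tends to zero. For large $L$ the ball $B_{s+D}$ embeds in $\T_L$, so this modification defines a competitor for the minimizer of Step 1. Using \eqref{E:glue} and lower semicontinuity, we obtain
\[
P(\E^\infty;B_s)\le P(\G;B_s)+\sum_j(|G_j|-V)^+.
\]
Together with \eqref{E:relabel}, this is \eqref{E:foam} after the dilation.

Since $|E_j|\le1$ after the dilation, the penalty in \eqref{E:foam} is at most $\Lambda\sum\bigl||F_j|-|E_j|\bigr|$. Hence \eqref{E:HB} holds, and the pressures are obtained as in Corollary \ref{C:reg}. This proves (b).

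\emph{Step 4: distribution of the area.} We use a cut-and-paste comparison in the manner of \cite{ACO}. Let $Q$ be an open cube of side $R$. Tile $\R^n$ with translates of the restriction of $\E$ to $Q$, using different labels in different translates. This partition is admissible in the weak formulation, so
\[
\tilde\kappa_nR^n\le P(\E;Q)+nR^{n-1}.
\]

Conversely, let $\F$ be admissible in the weak formulation, with density $\delta$. Packing large balls with disjoint translates $Q'$ of $Q$ shows that $\inf_{Q'}P(\F;Q')\le\delta R^n$. Replace $\E$ inside $Q$ by a translate of the restriction of $\F$ to $Q'$, with new labels. All volumes remain at most one, so (b) gives
\[
P(\E;\overline Q)\le P(\F;Q')+2nR^{n-1}.
\]
Taking the infimum over $Q'$ and then over $\F$, we get $P(\E;\overline Q)\le\tilde\kappa_nR^n+2nR^{n-1}$.

By Proposition \ref{P:equiv}, these two bounds are the estimate in (c). Finally, approximating $B_R$ from inside and outside by unions of cubes of side $\sqrt R$ shows that $P(\E;B_R)/|B_R|\to\kappa_n$.
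\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{Mor08}
\bibitem[ACO]{ACO} G. Alberti, R. Choksi, F. Otto, Uniform energy distribution for an isoperimetric problem with long-range interactions, \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem[Alm]{Alm} F. J. Almgren, Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints, \emph{Mem. Amer. Math. Soc.} 4 (1976), no. 165.
\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem[CDM]{CDM} M. Caroccia, K. DeMason, F. Maggi, On the emergence of almost-honeycomb structures in low-energy planar clusters, preprint, 2025.
\bibitem[CM]{CM} M. Caroccia, F. Maggi, A sharp quantitative version of Hales' isoperimetric honeycomb theorem, \emph{J. Math. Pures Appl.} 106 (2016).
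\bibitem[CN]{CN} A. Cesaroni, M. Novaga, Minimal periodic foams with equal cells, in \emph{Anisotropic isoperimetric problems and related topics}, Springer INdAM Series, 2024.
\bibitem[Cho]{Cho} J. Choe, On the existence and regularity of fundamental domains with least boundary area, \emph{J. Differential Geom.} 29 (1989).
\bibitem[DM]{DM} B. Dacorogna, J. Moser, On a partial differential equation involving the Jacobian determinant, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).
\bibitem[EF]{EF} L. Esposito, N. Fusco, A remark on a free interface problem with volume constraint, \emph{J. Convex Anal.} 18 (2011).
\bibitem[Gal]{Gal} S. Gallot, In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes, \emph{Ast\'erisque} 163--164 (1988).
\bibitem[Hal]{Hal} T. C. Hales, The honeycomb conjecture, \emph{Discrete Comput. Geom.} 25 (2001).
\bibitem[HM]{HM} A. Heppes, F. Morgan, Planar clusters and perimeter bounds, \emph{Philos. Mag.} 85 (2005).
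\bibitem[Hut]{Hut} M. Hutchings, The structure of area-minimizing double bubbles, \emph{J. Geom. Anal.} 7 (1997).
\bibitem[LM]{LM} G. P. Leonardi, F. Maggi, Improved convergence theorems for bubble clusters II. The three-dimensional case, \emph{Indiana Univ. Math. J.} 66 (2017).
\bibitem[Mag]{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem[MT]{MT} U. Massari, I. Tamanini, On the finiteness of optimal partitions, \emph{Ann. Univ. Ferrara} 39 (1993).
\bibitem[MN]{MN} E. Milman, J. Neeman, The structure of isoperimetric bubbles on $\R^n$ and $\mathbb S^n$, \emph{Acta Math.} 234 (2025).
\bibitem[Mor94]{Mor94} F. Morgan, Soap bubbles in $\R^2$ and in surfaces, \emph{Pacific J. Math.} 165 (1994).
\bibitem[Mor08]{Mor08} F. Morgan, Existence of least-perimeter partitions, \emph{Philos. Mag. Lett.} 88 (2008).
\bibitem[MFN]{MFN} A. Mu\~noz Flores, S. Nardulli, Local H\"older continuity of the isoperimetric profile in complete noncompact Riemannian manifolds with bounded geometry, arXiv preprint, 2016.
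\bibitem[Sim]{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[SM]{SM} J. M. Sullivan, F. Morgan, Open problems in soap bubble geometry, \emph{Internat. J. Math.} 7 (1996).
\bibitem[TC]{TC} I. Tamanini, G. Congedo, Optimal segmentation of unbounded functions, \emph{Rend. Sem. Mat. Univ. Padova} 95 (1996).
\bibitem[Tay]{Tay} J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, \emph{Ann. of Math.} 103 (1976).
\end{thebibliography}
\end{document}
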